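# A finitely presented infinite group with exactly two conjugacy classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an infinite finitely presented group in which all nontrivial elements are conjugate. More generally, every countable torsion-free group with solvable power problem embeds in such a group. This answers a problem listed by Sapir and disproves a conjecture of von Puttkamer and Wu on classifying spaces for virtually cyclic subgroups.

## 1. Introduction

Juan-Pineda and Leary [JL] conjectured that a group with a cocompact classifying space for its virtually cyclic subgroups is virtually cyclic. As Nucinkis and Petrosyan [NP] recall, the known cases are proved by looking at the 0-skeleton. A model with finitely many orbits of 0-cells exists exactly when the group has property *BVC*: every virtually cyclic subgroup is conjugate into one of finitely many virtually cyclic subgroups.

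Von Puttkamer and Wu conjectured that finitely presented groups with BVC are virtually cyclic [PW, Conjecture B]. This is known for solvable, linear, one-relator and acylindrically hyperbolic groups, among others [PW].

The extreme test case is a group whose nontrivial elements are all conjugate. Infinitely generated examples go back to [HNN]. Ivanov constructed finitely generated infinite groups with finitely many conjugacy classes [Ol, Theorem 41.2]. The best previous result is Osin's [Os]: every countable torsion-free group embeds in a *finitely generated* group with two conjugacy classes. These constructions impose infinitely many relations. The existence of a finitely presented infinite example is Problem 1.4 in [S].

The *power problem* for a group with enumerated generators asks, given words $u,v$, whether $u\in\langle v\rangle$.

**Theorem.** *Every countable torsion-free group $L$ with solvable power problem embeds in a finitely presented, infinite, torsion-free group with exactly two conjugacy classes.*

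Taking $L$ free of rank 2 gives the following.

**Corollary.** *There is a finitely presented torsion-free simple group which*

1. *has BVC and is not virtually cyclic;*
2. *has exponential growth and bounded conjugacy growth;*
3. *is divisible, and in fact verbally complete.*

Part 1 disproves Conjecture B of [PW] and answers Question B there negatively. Guba and Sapir [GS] noted that no finitely presented group was known with exponential growth and subexponential conjugacy growth. Part 3 holds because every nontrivial word takes a nontrivial value. Finitely generated examples for part 3 are due to Guba and to Mikhajlovskii and Olshanskii (see [Os]).

"Power problem" cannot be replaced by "word problem". A finitely presented group with two classes has solvable conjugacy problem, and Darbinyan [D] found torsion-free groups with solvable word problem that embed in no group with solvable conjugacy problem. The cocompact conjecture of [JL] is not settled here.

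**Idea.** Let $g_1,g_2,\dots$ be a computable sequence in a free group $F$. We build an embedding $\iota:F\to H$, where $H$ is finitely presented, has the coarse geometry of a free product, and makes all $\iota(g_j)$ conjugate. For an epimorphism $\phi:F\to H$ we then impose $\iota=\phi$, which takes finitely many relations. In the quotient $G$ all $\phi(g_j)$ are conjugate. By Kleene's recursion theorem the sequence may refer to $G$ itself and list its nontrivial classes. The work is to show that $G$ does not collapse and that the listing never stalls.

The diagram estimates are in the spirit of Olshanskii's graded small cancellation theory [Ol, Os]. The projections are modelled on [BBF].

**Results used.**

- **(F1)** A finitely generated group with solvable word problem embeds undistorted in a finitely presented group with solvable word problem [BORS, Theorem 1.1].
- **(F2)** Every finitely presented group is a quotient of a torsion-free hyperbolic group by a finitely generated normal subgroup [R].
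- **(F3)** A group acting on a simply connected complex with a triangle as strict fundamental domain is the colimit of the stabilizers of the faces of that triangle [BH, II.12].
- **(F4)** A finite simple planar graph can be oriented with all out-degrees at most 3, and at most 2 if it is bipartite. One prescribed vertex can be given out-degree 0. This follows from Euler's formula and [Ha].

**Constants.** Constants in $O(\cdot)$ are absolute, and $p\approx q$ means that the distance is $O(1)$. Proposition 4.1 provides an absolute constant $K$. We then choose, in order, a small $\delta>0$, a large $\tau$, and a much larger integer $S_0$. Put $N_0=S_0^{12}$ and $M=2N_0$. Implied constants do not depend on these choices.

## 2. The groups $H$ and $G$

### 2.1 An embedding lemma

Call a countable group *good* if it is torsion-free and has solvable power problem. Good groups are closed under:

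- finite direct products;
- free products of uniformly given families;
- amalgams and HNN extensions along computable isomorphisms of decidable subgroups, allowing a computable family of stable letters.

The factors are decidable subgroups of the result. This follows from normal forms. To test $u\in\langle v\rangle$ in an amalgam or HNN extension, cyclically reduce $v$. Then either $v$ lies in a factor or length bounds the exponent.

**Lemma 2.1.** *Every good group $L$ embeds computably, as a decidable subgroup, in a finitely presented good group.*

*Proof.* By the two-generator embedding of [HNN] and the closure properties, assume that $L$ is finitely generated. By (F1), $L$ is a decidable subgroup of a finitely presented group $Q$ with solvable word problem. Take $\pi:R\to Q$ as in (F2). Then $B=\pi^{-1}(L)$ is finitely generated and decidable. Following Higman's rope trick [Hi], form
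$$\langle R\times L,\ s\mid s^{-1}(b,1)s=(b,\pi b)\ \ (b\in B)\rangle .$$
This group is good and contains $L$ as a decidable subgroup.

Generate $B$ by generators of $\ker\pi$ and lifts $b_i$ of the generators $l_i$ of $L$. If $r(l_i)$ is a relator of $L$, then $r(b_i)\in\ker\pi$ commutes with $s$, which forces $r(l_i)=1$. So the relators of $L$ are redundant. ∎

### 2.2 The complex $Y$

Let $F$ be free of rank $r$, and let $e$ be the index of a Turing machine. Suppose that on inputs $1,\dots,j$ the machine halts with outputs $(g_i,n_i)$, where $g_i\in F$ is a nonempty positive word and $n_i>N_0$. Then *level $j$ exists*, and $N_j$ denotes $n_j$ plus the total running time on these inputs. Whether a given number equals some $N_j$ is decidable. Level 0 always exists.

Let $T$ be the Cayley tree of $F$, with identity vertex $o$. Subdivide each edge into $M$ unit edges, and call the result a *petal*.

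For a level $j\ge1$ put $N=N_j$, and let $(v_i)$ be the vertices of the axis of $g_j$ in $T$. Triangulate the grid $\mathbb Z\times\{1,\dots,N-1\}$ by parallel diagonals. Cone its top row to an *apex*. Attach its bottom row to the axis by the simplicial mapping cylinder of $(i,1)\mapsto v_{\lfloor i/10N\rfloor}$. This is a *cone*, and $\langle g_j\rangle$ acts on it. Attach one translate for each coset of $\langle g_j\rangle$ in $F$.

Finally attach an auxiliary triangle along each unit edge of $T$, so that every simplex lies in a triangle. The result is a simply connected $F$-complex $Y$, with edge-path metric $d$.

We use the following terms.

- The *cells* of level 0 are the petals, and those of level $j\ge1$ are the cones over translates of the axis of $g_j$.
- The *base* of a petal is its pair of ends. The base of a cone is its axis, and the *open cone* is the complement of the base.
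- *Points* are the vertices of $T$ and of the grids. The group $F$ acts freely on them.
- The point $p=(i,t)$ has *height* $t(p)=t$ and *foot* $v_{\lfloor i/10N\rfloor}$. A point of $T$ has height 0 and is its own foot.

We will often use:

> **(W)** The foot map is 1-Lipschitz away from the apexes. A path of length at most $2N$ in an open cone either passes through the apex or has ends whose feet are at distance at most 1.

For a cone $c$, let $d^c$ be the pseudometric obtained by collapsing the complement of the open cone to a point. For $p,q$ in the open cone, $d^c(p,q)$ is the smaller of $t(p)+t(q)$ and their distance within the open cone. Thus $d^c\le N$ and $\sum_c d^c\le d$.

The metric $d$ is computable. Given an upper bound for $d(p,q)$, only finitely many levels have usable apexes, and we need only consider cones meeting the segment between the two feet.

### 2.3 The group $H$

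Call the triangles of the barycentric subdivision of $Y$ *chambers*. Their vertices have types $0,1,2$, and $F$ acts freely on chambers. Choose orbit representatives $\sigma$, one of which, $\sigma_0$, contains $o$.

Let $Z_0$ be the rose for $F$, together with a new vertex $*$ and an edge $h_\sigma$ from the rose to $*$ for each representative. Put $H_0=\pi_1(Z_0,*)$ and $\iota(u)=h_{\sigma_0}^{-1}uh_{\sigma_0}$.

For each lifted Cayley tree in the universal cover of $Z_0$, take a copy of $Y$, called a *piece*. The edge $h_\sigma$ at the vertex $u$ corresponds to the chamber $u\sigma$. Identify chambers, preserving types, when their edges end at the same lift of $*$. This gives a tree $X_0$ of pieces glued along chambers, and $H_0$ acts simply transitively on its chambers.

A *step* is a word $h_\sigma^{-1}uh_{\sigma'}$. It leads from one chamber of a piece to another. The stabilizer of a face of the base chamber consists of the elements whose reduced form uses only steps preserving that face. So it is decidable.

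We enlarge $H_0$ twice, using Lemma 2.1.

1. Embed the free product of the groups $H_0$, over all $(r,e)$, in a finitely presented good group $E$. Amalgamate three copies of $E$ to $H_0$ along the three edge stabilizers. The resulting group $H_1$ acts on a tree $X_1$ of copies of $X_0$ glued along edges. Its vertex stabilizers are again decidable by normal forms.
2. Form the HNN extension of $H_1*\langle a\rangle*L$ that conjugates each $\iota(g_j)$ to $a$. Embed the free product of these groups, over all $(r,e)$, in a finitely presented good group $V$. Amalgamate three copies $V_0,V_1,V_2$ of $V$ to $H_1$ along the three vertex stabilizers. The resulting good group $H$ acts on a tree $X$ of copies of $X_1$ glued along vertices.

The complex $X$ is simply connected, and $H$ acts simply transitively on its chambers. Edge stabilizers are copies of $E$, and vertex stabilizers are copies of $V$. By (F3), **$H$ is finitely presented**, with a presentation computable from $(r,e)$.

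The element $\iota(g_j)$ fixes an apex, so it is conjugate in $H_0$ into the stabilizer of the base vertex of type 0. Hence **every $\iota(g_j)$ is conjugate in $H$ to $a\in V_0$.**

The group $V$ does not depend on $(r,e)$. Fix a finite symmetric generating set of $V$ not containing 1, and let $r$ be three times its size. Let $\phi:F\to H$ send the free generators, or *letters*, to the resulting generators of $V_0,V_1,V_2$. Define the finitely presented group
$$G=H/\langle\!\langle\,\iota(z)\phi(z)^{-1}: z\text{ a letter}\,\rangle\!\rangle .$$
The index $e$ will be chosen in Section 6.

### 2.4 Projections

Whenever several complexes were glued along a simplex above, choose in each of them a piece containing that simplex, and join these pieces to one of their number. This gives a tree $\mathcal T$ whose vertices are the pieces. Each edge is labelled by a simplex, and the unions of the pieces on its two sides meet only in that simplex. Making least choices in an enumeration, we can compute geodesics in $\mathcal T$. The tree is not $H$-invariant.

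From now on, points and cells belong to the disjoint union $\mathcal Y=H\times_FY$ of the pieces. For a piece $P$ and a point $x\in P$, put $\pi_P(x)=x$. For $x\notin P$, let $\pi_P(x)$ be a fixed point of $P$ next to the simplex labelling the first edge of $\mathcal T$ from $P$ towards $x$. Define $\pi_P(P')$ likewise for a piece $P'\ne P$.

Any vertex of $P$ nearest to $x$ in $X$ is $\approx\pi_P(x)$. Hence $\pi_{hP}(hx)\approx h\pi_P(x)$. Also $\pi_P(x)\approx\pi_P(y)$ whenever $x,y$ are at distance $O(1)$ in $X$.

The *crossings* of a pair of points $b=(x,y)$ are the pairs $(\pi_Px,\pi_Py)$, listed in order along the geodesic of $\mathcal T$. Their ends are *gates*, and their *lengths* are measured by $d$. The *weight* $\omega(b)$ is 1 plus the greatest length of a crossing. Translating $b$ by $H$ moves the gates by $O(1)$ and preserves the order of all crossings longer than some absolute bound.

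Write $\equiv$ for equality of points or cells modulo $\ker(H\to G)$, and write $\bar c$ for the class of a cell $c$. Pairs $(x_i,y_i)$ form a *chain* if $y_i\equiv x_{i+1}$, and are *consecutive* if $y_i=x_{i+1}$. Two chains are *equivalent* if their initial points and their terminal points agree under $\equiv$.

## 3. Reduced pairs and rails

Let $0.9\le\theta\le0.96$. The *landing set* $\Lambda(p)$ of a point $p\in T$ is $\{p\}$. For $p=(i,t)$ in a cone, it is the whole axis if $t\ge\theta N$. Otherwise it consists of the feet of the points $(i',t)$ with $|i'-i|\le3t$, so it is one vertex or two adjacent vertices.

The *trace* $\beta(p,q)$ of a crossing is empty if $p,q$ lie in one open cone and $t(p)+t(q)\ge\theta N$. Otherwise it is the set of edges of $T$ separating $\Lambda(p)$ from $\Lambda(q)$.

The *material* of a crossing in a cell $c$ is $d^c(p,q)$ if $c$ is a cone, and $|\beta(p,q)\cap c|$ if $c$ is a petal. Let $m_{\bar c}(b)$ be the greatest material of a crossing of $b$ in a cell of the class $\bar c$. Let $\mu_j(b)$ be the greatest material in a cell of level $j$.

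A *candidate* of level $j$ in a pair consists of distinct cells $c,c'$ of that level and crossings $(p,q)$, $(p',q')$, in this order, such that:

- If $j\ge1$, then $p\in c$ and $q'\in c'$ have heights at least $(1.6-\theta)N_j$. The two crossings may coincide.
- If $j=0$, the crossings are distinct and their materials in $c$ and $c'$, respectively, add up to at least $(1.7-\theta)M$.
- (*Tightness.*) If the crossings are distinct, then $q$ and $p'$ are within $\theta\delta N_j$ of the bases of $c$ and $c'$, and all crossings between them have length at most $\theta\delta N_j$.

A pair is *$\theta$-reduced* if:

- **(R1)** every trace has at most $(1.5-\theta)M$ edges in each petal;
- **(R2)** no candidate has $c\equiv c'$.

*Reduced* means $0.93$-reduced. The definitions give the following facts.

**(a)** Moving gates by $O(1)$, and in particular translating by $H$, costs at most $0.01$ in $\theta$.

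**(b)** We may cut a pair at a gate, or at a vertex of a shortest segment joining the landing sets of a crossing whose trace is given by the second clause. The resulting *subpairs* of a $\theta$-reduced pair are $\theta$-reduced.

**(c)** Under (R1), a crossing of length $d$ satisfies $|\beta|\le\min(d,1.2M)$ and $d\le|\beta|+2+2\sum_c d^c$.

**(d)** Under (R1), the two materials in a candidate of level $j$ are each at least $0.4N_j$ and total at least $1.2N_j$. A pair with $\mu_j<0.4N_j$ for all $j$ is $0.96$-reduced.

**(e)** Suppose $s$ consecutive pairs have $\mu_j\le N_j/100s$ for all $j\ge1$. Then the material of their concatenation in any cell is at most the sum of their materials plus $O(s)$.

For cones, (e) is the triangle inequality. For petals, consider the projections of the endpoints to one piece. If one has height at least $N/3$, they are all joined by a short path in its open cone, and by (W) the trace has at most one edge. Otherwise each trace differs by at most two edges from the segment between the feet.

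**Lemma 3.1.** *Let $w\in H$ and let $P$ be a piece with $wP\ne P$. Put $x_i=\pi_P(w^ix)$ and $\alpha^\pm=\pi_P(w^{\pm1}P)$. For each $i$, either $x_i=\alpha^+$ or $x_{i-1}\approx\alpha^-$.*

*Proof.* If $x_i\ne\alpha^+$, then $\pi_{wP}(w^ix)=\pi_{wP}(P)$, since $\mathcal T$ is a tree. Translate by $w^{-1}$. ∎

A *rail* $(w,x)$ consists of $1\ne w\in H$ and a point $x$, and is of one of two kinds.

- *Flat:* $\omega(x,wx)\le5\tau$.
- *Axial:* $x=\pi_Q(w^{-1}Q)$ for a piece $Q\ne wQ$, and $d(x,\pi_Q(wQ))\ge\tau$.

A rail is *sound* if it is flat or if $(x,w^3x)$ is $0.94$-reduced. Its *rail pairs* are the pairs $(hx,hw^mx)$ with $h\in H$ and $m\in\mathbb Z$.

**Lemma 3.2.** *The rail pairs of a rail have weight bounded by a computable number, which is $O(\tau)$ in the flat case. If the rail is sound, they are reduced.*

*Proof.* Suppose the rail is flat. If $wP\ne P$, Lemma 3.1 shows that the sequence $x_i$ moves in steps $O(\tau)$ and stays $O(\tau)$-close to $\{\alpha^-,\alpha^+\}$. So it has diameter $O(\tau)$. If $wP=P$, then $w$ moves $\pi_Px$ by $O(\tau)$ but moves its foot by at least $M$. By (W), $\pi_Px$ is $O(\tau)$-close to an apex fixed by $w$, which gives the same bound.

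If the rail is axial, the pieces $w^iQ$ lie in order on a line of $\mathcal T$. Up to $O(1)$, the crossings along this line are the translates of those of $(x,wx)$. By tightness a candidate spans at most one period. So it translates to a candidate of $(x,w^3x)$. ∎

**Standing assumptions.** For each level $j\ge1$ we are given a rail $(w_j,x_j)$ with $w_j=\phi(g_j)$, and a positive integer $B_j$.

The *light path* of a letter or inverse letter $z$ is the pair $(o,\phi(z)o)$. Its weight is at most an absolute integer $\omega_0$. The light path of $g_j^m$ consists of a fixed sequence of pairs of weight $O(1)$ from $o$ to $x_j$, then $(x_j,w_j^mx_j)$, then the translated sequence back to $w_j^mo$. Let $\omega_j\ge|g_j|+3B_j$ be an integer bounding its total weight for all $m$.

Give letters and their inverses cost $\omega_0$, and give each $g_j^m$ cost $\omega_j$. Let $\lambda(u)$ be the least cost of a factorization of $u\in F$. Concatenation gives a light path for $u$. Put $S_j=(N_{j-1}\omega_j)^2$. We assume:

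- **(A1)** $N_j\ge S_j^{12}$.
- **(A2)** If $g_j^m$, with $m\ne0$, is a product of conjugates of elements $u_i\in F$, then $\sum\lambda(u_i)\ge3B_j$.

For $k\in H$, let $\operatorname{Area}(k)$ be the least value of $\sum\lambda(u_i)$ over all expressions of $k$ as a product of conjugates of the elements $\iota(u_i)\phi(u_i)^{-1}$. It is infinite if $k\ne1$ in $G$.

A pair is *reduced up to area $A$* if (R1) holds and no candidate has $c'=kc$ with $\operatorname{Area}(k)\le A$. The proof of Lemma 3.2 respects this refinement. Our induction hypothesis will be:

> **(H$_A$)** For every level with $B_j\le A$, the rail pairs of $(w_j,x_j)$ are reduced up to area $A-B_j$, and $\operatorname{Area}(w_j^m)>A-B_j$ for $m\neq0$. Also $\operatorname{Area}(\phi(z))>A-1$ for every letter $z$.

## 4. Comparing reduced pairs

**Proposition 4.1.** *Assume (H$_A$). Let $y=(x,x')$ and $b_1,\dots,b_s$ be $H$-translates of pairs reduced up to area $A$. Suppose the $b_i$ are consecutive and lead from $x$ to $kx'$, where $\operatorname{Area}(k)\le A$. Put $\Omega=\sum\omega(b_i)$.*

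1. *We have $\omega(y)\le K(\Omega+1)$. If $K\Omega<M$, then $k=1$.*
2. *Let $n,s\ge1$, and suppose $K\sum_i(\mu_j(b_i)+N_{j-1})<N_j$ for all levels $j\ge n$. Then every cone $c$ of level at least $n$ satisfies*
$$m_{\bar c}(y)\le K\sum_i\big(m_{\bar c}(b_i)+N_{n-1}\big).$$
3. *If $s=1$ and $b_1=(x,w^mx)$ for an axial rail $(w,x)$, then $|m|$ is at most twice the number of crossings of $y$.*

### 4.1 Diagrams

Choose $H$-equivariantly a chamber containing each point, taking the base chamber for $o$. The *word* of a pair has one step for each crossing, and $O(1)$ elements of the groups $V_i$ between successive steps.

Let $Z$ be the iterated graph of spaces over $Z_0$ given by the two amalgamations of §2.3. A cheapest expression for $k$ gives a map to $Z$ from a disc with holes, which we view in the sphere. The outer boundary reads the words of the $b_i$ and the inverse of the word of $y$.

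Each inner hole is a *face*, of cost $\lambda(u)$ for some $u\neq1$. Its boundary consists of the *heavy* step $\iota(u)$ and the words of the light path of $u$. The words of pairs on all these boundaries are called *sides*. Each side is *owned* by a face or by the outer hole.

**Tracks and blocks.** Make the map transverse to the edge spaces of the last amalgamation. Their preimages are arcs and circles, called *tracks*. Remove the circles that enclose no face. Along each track, write its label as a product of steps and elements of copies of $E$ that fix the corresponding vertex. Repeat this for the first amalgamation in the remaining part. The chambers along a lift of any track share a vertex of $X$.

Now cut the part mapping to $Z_0$ along the preimages of the midpoints of the edges $h_\sigma$. Closed preimages have trivial label, so by minimality they enclose no face and can be removed. The components on the side of the rose are *blocks*.

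A boundary component of a block is a cyclic sequence of steps, and it lifts to a sequence of steps in one piece. Deleting the heavy steps leaves *gaps*. A gap is *closed* if it is a whole boundary component, and *open* otherwise.

An open gap leads from $o$ to $uo$ for some $u\in F$, its *holonomy*. Put $\lambda(\gamma)=\lambda(u)$. The holonomy of a closed gap is defined up to conjugacy, and we let $\lambda(\gamma)$ be the minimum over conjugates.

Let $\lambda(\mathcal B)$ be the total cost of the faces whose heavy steps lie on the block $\mathcal B$. We can delete these faces, use $\phi$ in place of $\iota$ on $\mathcal B$, and insert one face along each gap. Minimality therefore gives
$$\lambda(\mathcal B)\le\sum_{\gamma\text{ a gap of }\mathcal B}\lambda(\gamma).\tag{4.1}$$

**Strings.** Suppose for now that there are no closed tracks, or that we are inside an innermost one, which we treat as a side of weight 1.

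Join each non-heavy step to a side by a *string*. If the step is on a side, the string is trivial. If it is on a track, cross that track and follow it to an end. If that end is on a second track, do the same again. The strings can be drawn disjointly and outside the blocks. The two ends of a lifted string are at distance $O(1)$ in $X$.

**Pockets and contacts.** Take two strings from one gap to one side. With the portions of the gap and the side between them, they form a simple closed curve. Its *pocket* is the complementary disc not containing the owner of the side. For a closed gap, use the portion that leaves the block outside the pocket.

The strings are *parallel* if the pocket contains no hole. A *contact* is a maximal run of steps with parallel strings. We identify it with its pair of endpoints.

Lift a hole-free pocket to $X$, so that the contact lies in a piece $P$. Each of its steps is either the side's own step in $P$, or is $O(1)$-close to the projection to $P$ of an end of the side. So a contact is of one of two kinds:

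- *short*, of length $O(1)$;
- *long*: it contains the step of exactly one crossing of the side, and agrees with that crossing up to $O(1)$.

Every sufficiently long crossing lies in exactly one long contact. Contacts satisfy (R1) with $\theta=0.92$.

**Sizes.** A gap *climbs* a cone if it reaches height at least $N/3$ in it. Fix a set $\mathcal C$ of cones, invariant under $\equiv$, that contains every cone climbed by a gap with nontrivial holonomy. This makes sense because the diagram lifts to the cover of $Z$ with deck group $G$. Define the pseudometric
$$\nu=\min(d,3M)+\sum_{c\in\mathcal C}d^c .$$
The *size* of a gap is the sum of the $\nu$-lengths of its contacts. The *$\nu$-weight* of a side is 1 plus the greatest $\nu$-length of its crossings. Always $\nu\le2d$. If $\mathcal C$ contains all cones, then $d\le2\nu$ on contacts, by (c).

### 4.2 The main estimate

A *region* $U$ is the whole disc, the inside of a closed track or closed gap, or a pocket not containing the outer hole. We require that it have no closed track in its interior.

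Declare at most one side on $\partial U$ to be *free*; for a pocket, its side is free. Let $\Omega_U$ be the total $\nu$-weight of the other sides on $\partial U$.

At most one gap $\gamma_U$ forms part of $\partial U$. The other gaps in $U$ are *interior*. If the block $\mathcal B$ of $\gamma_U$ lies in $U$, put $\kappa_U=\min(\lambda(\gamma_U),\lambda(\mathcal B))$. Otherwise put $\kappa_U=0$.

**Lemma 4.2.** *For every region $U$ and every admissible $\mathcal C$:*

1. *The sides of faces in $U$ reached by the strings of any one gap, including $\gamma_U$, have total weight $O(\kappa_U+\Omega_U/M)$. The gap has at most four contacts with each of them.*
2. *The interior gaps of any one block have total size $O(\kappa_U+\Omega_U)$.*
3. *An interior gap has at most two contacts with a side on $\partial U$, and these carry at most $0.999$ of its size.*
4. *An interior gap $\gamma$ with nontrivial holonomy has size $\sigma\ge M$, and $\lambda(\gamma)=O(\sigma/M)$.*

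By (4.1) and parts 2 and 4, a region with $\kappa_U=0$ contains a face only if $M=O(\Omega_U)$.

*Proof.* We induct on the number of faces and interior gaps, for all $\mathcal C$ at once.

**Step 1: few contacts.** Fix a side of a face in $U$. Consider pockets between successive strings from a gap to this side that contain the exterior of $U$. Their intervals on the side are nested. Cut the side in two, just inside one end of the innermost interval. This divides no contact. Do this for every such side. Afterwards, all pockets we need lie in $U$ and are smaller regions.

By induction, a pocket contains a face only if it contains the block of its gap and that gap is open with nontrivial holonomy. When the gap is collapsed to a point, the pockets between its successive strings become disjoint. At most one of them contains the block. So a gap has at most two contacts with each side, and at most one if it is closed or has trivial holonomy. Call these contacts together a *bundle*.

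A closed gap that is an inner boundary of its block encloses no face, by induction. It therefore has trivial holonomy.

**Step 2: excluded holonomies.** *The holonomy $u$ of a closed interior gap is not conjugate to a letter, an inverse letter, or a nontrivial power of some $g_j$.*

Suppose it is. The gap is then the outer boundary of its block $\mathcal B$. By parts 2 and 4 for the region inside it, the other gaps of $\mathcal B$ have total cost at most $\lambda(\mathcal B)/2$. The surgery used for (4.1) gives
$$\operatorname{Area}(\phi(u))\le A-\lambda(\mathcal B)/2.$$
Since $\mathcal B$ is planar, $u$ is a product of conjugates of the labels of its faces and the holonomies of its other gaps. So $\lambda(\mathcal B)>0$, and by (A2) $\lambda(\mathcal B)\ge2B_j$ in the case of a power of $g_j$. This contradicts (H$_A$).

**Step 3: proof of part 4.** If the gap climbs no cone, (W) and (c) show that the distance between the feet of the ends of a contact is at most its $\nu$-length. So the feet give a walk in $T$ of length at most $\sigma$ representing the holonomy. This proves both assertions.

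In general, consider a maximal run of contact endpoints in one open cone, of level $j$, during which that cone is climbed. By Step 2 it is not a whole closed gap. With its entering and leaving contacts, it contributes at least $N_j/2$ to the size. In the walk, replace it by a jump along the axis. The jump and the two adjoining traces cost $O(\omega_j)\le N_j/M$. Part 4 follows.

**Step 4: no bundle carries more than $0.999$ of the size of an interior gap.** This includes part 3.

For trivial holonomy it is the triangle inequality. Let the holonomy be $u\ne1$ and the size be $\sigma\ge M$, and suppose the claim fails. Everything other than the long contacts of the offending bundle has total $\nu$-length at most $\sigma/500$. Call this *the rest*.

*Case 1: an open gap with one long contact.* The rest joins the ends of this contact to $o$ and $uo$. So its $\nu$-length is at most $3M+\sigma/500$, and $\sigma\le4M$. Thus no cone is climbed, and the feet of its ends are within $M/100$ of $o$ and $uo$. Its trace covers $0.9$ of a petal, contrary to (R1).

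*Case 2: two long contacts.* They correspond to crossings $(p,q)$ and $(p',q')$ of the side. Up to reversal, the gap runs
$$o\rightsquigarrow q\to p\rightsquigarrow q'\to p'\rightsquigarrow uo .$$
Consider the pocket bounded by the middle portion and the outermost strings of the two contacts. It contains the block and the first and last portions of the gap.

Apply parts 1 and 2 to this pocket, with $\mathcal C$ the set of all cones. The first and last portions have length $O(\lambda(u))=O(\sigma/M)$. So do all crossings of the side between the two given ones.

One of the following holds:

- **(α)** $p,q'$ have heights at least $0.7N$ in a common cone, and $\sigma\le3N$;
- **(β)** $p,q'$ have heights below $0.71N$ in any cones containing them, and their feet are within $M/20$.

Indeed, if $\sigma\le20M$ then no cone is climbed and (β) holds. If $\sigma>20M$, then $p$ or $q'$ has height at least $\sigma/3$ in a cone of $\mathcal C$. The rest then joins $p$ to $q'$ inside that open cone by a path of length at most $N/100$. Now use (W).

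In case (α), the cone gives a candidate of the side. It is tight because $O(N/M)+2M<0.9\,\delta N$.

In case (β), the portion from $q$ to $p'$ can be represented by a walk of length at most $3M$ in $T$. The argument of Step 3 then gives $\lambda(u)=O(1+\lambda(u)/M)$, so $\lambda(u)=O(1)$. Hence $q\approx o$ and $p'\approx uo$. The two traces cover $[o,uo]$ except for at most $M/10$ edges, and by (R1) each has length below $0.6M$. So $[o,uo]$ is a single petal, and it gives a candidate of level 0.

In both cases the two cells of the candidate differ by the label of the loop around the pocket. This label has area at most $A$. If the side is a rail pair of level $j$ owned by a face, the area is at most $A-B_j$, because the owner is outside the pocket. Other sides of faces have no long contacts. This contradicts (H$_A$) or the hypothesis on the outer sides.

*Case 3: a closed gap with one long contact $(p,q)$.* The rest joins $q$ to $up$, and the same dichotomy applies to these two points.

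In case (α) we have $p\in c$ and $q\in uc$, with $uc\ne c$ by Step 2. This is a candidate whose crossings coincide. The disc inside the gap does not contain the owner of the side, so we get a contradiction as before.

In case (β), $u$ has translation length less than $2M$ on $T$. So it is conjugate to a letter or an inverse letter, contrary to Step 2.

**Step 5: counting.** For an interior gap $\gamma$, let $r(\gamma)$ be its size minus its largest bundle. By Steps 3 and 4, its size is $O(r(\gamma))$ and $\lambda(\gamma)=O(r(\gamma)/M)$.

Call $\gamma$ a *bridge* if its second largest bundle exceeds $r(\gamma)/2$. One string from each of its two largest bundles, with the portion of $\gamma$ between them, forms an arc between two sides. For a fixed pair of sides, collapse each side to a point. The arcs of its bridges then divide the sphere into bigons.

Mark any gap, possibly $\gamma_U$. *Discard* a bigon if it does not meet the marked gap and contains neither the exterior of $U$ nor an owner of one of the two sides. Each block, together with its faces, lies in a single bigon for each pair of sides. A block in $U$ *survives* if it lies in no discarded bigon.

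At most five bigons are kept for each pair of sides, so at most ten of its bridges belong to surviving blocks. Strings cannot cross bridges. Hence the following strings end on sides of surviving faces or on $\partial U$:

- all strings in $U$ of the marked gap;
- all strings of interior non-bridges in surviving blocks;
- the two chosen strings of each bridge in a surviving block.

The block of the marked gap survives, if it lies in $U$.

Let $W$ be the total cost of the surviving faces. The sides of these faces and the non-free sides on $\partial U$ have total $\nu$-weight $O(W+\Omega_U)$.

Apply (F4) to the simple graph on sides whose edges come from bridges of surviving blocks, giving the free side out-degree 0. For a bridge, $r(\gamma)$ is at most a constant times the $\nu$-weight of either of its sides. So these bridges contribute $O(W+\Omega_U)$ to $\sum r(\gamma)$.

Next apply (F4) to the bipartite graph of sides and interior non-bridges of surviving blocks, whose edges are bundles. At most two bundles point away from a gap. So the bundles pointing towards a non-bridge $\gamma$ carry at least $r(\gamma)/2$. At most two bundles point away from each side, and none from the free side. So these gaps also contribute $O(W+\Omega_U)$.

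Summing over the interior gaps of surviving blocks and using (4.1), we get
$$\sum r(\gamma)=O(W+\Omega_U),\qquad W\le\kappa_U+O\big((W+\Omega_U)/M\big).$$
As $M$ is large, $W=O(\kappa_U+\Omega_U/M)$. Parts 1 and 2 follow. ∎

### 4.3 Proof of Proposition 4.1

An innermost closed track would bound a region with a face, $\kappa_U=0$ and $\Omega_U=O(1)$. So there are no closed tracks. Apply Lemma 4.2 to the whole disc, with $y$ free.

(1) Take all cones for $\mathcal C$. Every gap has size $O(\Omega)$, and every sufficiently long crossing of $y$ is a contact. If there is a face, then $M=O(\Omega)$.

(2) Suppose the highest level $j$ climbed by a gap with nontrivial holonomy is at least $n$. Let $\mathcal C$ consist of the cones of level at most $j$. That gap has size at least $N_j/2$ and at most $O(\sum_i(\mu_j(b_i)+N_{j-1}))$, a contradiction. So we may let $\mathcal C$ consist of $\bar c$ and the cones of level below $n$. Lemma 4.2(2) gives the estimate.

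(3) Take all cones for $\mathcal C$, and put $\ell=\omega(x,wx)$. Then $\ell\ge\tau$ and $\Omega=O(\ell)$. The side $b_1$ has at least $|m|$ crossings of length at least $\ell-O(1)$.

Consider the gap containing one of them. By Lemma 4.2(3), its contacts with other sides carry at least $\ell/3000$. By Lemma 4.2(1), sides of faces account for only $O(\ell/M)$. So the gap has a long contact with $y$. Each crossing of $y$ serves at most one gap, and each gap has at most two contacts with $b_1$. ∎

## 5. Existence of reduced pairs and sound rails

In this section assume (H$_A$) for all $A$. Then $\iota(g_j)$ has infinite order in $G$, so open cells embed in $\mathcal Y/{\equiv}$. Proposition 4.1 applies to any chain of reduced pairs and any equivalent reduced pair.

Any two points of the base of a cell of level $k$ are joined, up to $\equiv$, by a chain of reduced pairs of total weight at most $S_k/10$. Call it a *connector*. For a petal, use the light path of a letter. For a cone, use $O(M)$ single edges, the light paths of $O(|g_k|)$ letters, and the light path of a power of $g_k$.

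A pair is *$k$-small* if $\mu_j\le N_j/S_k^4$ for all levels $j>k$. Every pair is $k$-small if $k$ is the last level or is sufficiently large.

**Proposition 5.1.** *For each level $k$:*

1. *Any chain of two $k$-small reduced pairs is equivalent to a $0.96$-reduced pair. Its initial point can be prescribed within its $\equiv$-class.*
2. *Let $g\in H$ be nontrivial in $G$, and let $b=(x,x')$ be $k$-small and $0.96$-reduced, with $x'\equiv gx$. Then $g$ is conjugate in $G$ to the element of a sound rail.*

Consequently every chain of reduced pairs is equivalent to a $0.96$-reduced pair, and every nontrivial element of $G$ is conjugate to the element of a sound rail.

*Proof.* We induct on $k$. Put $S=S_k$ and $N=N_k$.

In part 2, if $g$ fixes the $\equiv$-class of a cell, then it is conjugate in $G$ to some $a^m$, and $(a^m,o)$ is a flat rail. Assume it fixes no such class. We then work equivariantly with the bi-infinite chain $(g^ib)$. In both parts, a *junction* is a place where two of the given pairs meet.

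**Step 1: straighten level $k$.** An *atom* is the part of a crossing in a cell $c$ of level $k$ in which it has material at least $S$. Precisely:

- for a petal, it is the part of the trace in $c$;
- for a cone containing both gates in its open part, it is the whole crossing;
- for any other cone, it runs between the gate in $c$ and the corresponding end of a shortest segment joining the landing sets.

Cutting at the ends of atoms gives reduced subpairs and increases no material.

While some remaining atom has material at least $S^7$, let $\bar c$ be the class of its cell. Replace the stretch from the first to the last remaining atom in $\bar c$ by a *unit*, defined below. This stretch may swallow earlier units. In the periodic case, start with the chosen atom, and extend the stretch as long as an atom in $\bar c$ remains between it and one of its two neighbouring translates.

To define the unit, view the ends of the stretch as points $p,q$ of one cell $c$. For a petal, let height mean distance to the nearer end, and define $d^c$ by collapsing the complement of its interior. If $d^c(p,q)$ is realized by a direct path in the petal or open cone, the unit is the single *leg* $(p,q)$. Otherwise it consists of a leg from $p$ straight down to the base, a connector, and a leg straight up to $q$.

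Legs are reduced, by (W). The length of a leg equals its $d^c$-length, and the total length of the legs is $d^c(p,q)\le N$.

Distinct units lie in distinct classes of cells; in the periodic case this holds for units at most a period apart. If the stretch contains no junction, it is a reduced subpair of weight at least $S^7$. Proposition 4.1(1) then shows that its legs have total length at least $S^6$. At most one unit, or one per period, can fail this bound.

A *cut* is a leg of length at least $S^4$ in a unit whose legs total at least $S^6$. The cuts divide the chain into *segments*, each consisting of at most $S$ reduced pairs. These pairs are $k$-small and have $\mu_k\le S^7$.

In the class of the cell of an adjacent cut, these pairs have material at most $S$. The one possible exception is a leg shorter than $S^4$ in the same unit, and in that case the cut has length at least $S^6/2$.

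**Step 2: repair the segments.** If $k\ge1$, start with a trivial pair and absorb the pairs of a segment one at a time, using part 1 for $k-1$. Proposition 4.1(2) compares each partial result with the corresponding original pairs, and gives
$$\mu_k\le S^9,\qquad \mu_j\le N_j/S^2\quad(j>k).\tag{5.1}$$
So all pairs involved are $(k-1)$-small, and the process can continue.

If $k=0$, translate the pairs of the segment by elements of $\ker(H\to G)$ to make them consecutive, and concatenate them. Now (5.1) follows from (e), and reducedness from (d).

In either case the segment is replaced by one $0.96$-reduced pair. The same estimates give:

> **(5.2)** Its material in the class of the cell of an adjacent cut of length $\ell$ is less than $\ell/200$.

Proceeding from left to right, we make the repaired segments and the cuts consecutive.

In the periodic case, assume for now that there are cuts. Construct one period in this way. It leads from a point $x_0$ to $wx_0$, where $w=g$ in $G$. Translate it by the powers of $w$. The translated segments are $0.95$-reduced, and the estimates change by $O(1)$.

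**Step 3: the concatenation is reduced.** When $k=0$, read heights and $d^c$ through the feet of the gates. As in (e), this changes materials by $O(1)$.

Call an end of a cut of length $\ell$ *low* if its height is at most $\ell/100$. The other end then has height at least $0.99\ell$.

Suppose two successive cuts lie in the same piece. Their facing ends are low: by (5.2) if their cells differ, and by the definition of a unit if their cells agree. So at most two successive cuts lie in one piece.

Together with the adjoining crossings of the repaired segments, these one or two cuts form a *composite* crossing. By (5.2), its material in the cell of a cut of length $\ell$ is at least $0.98\ell$. In particular its gates differ, so the concatenated path in $\mathcal T$ does not backtrack. The crossings of the concatenation are therefore the composite crossings and unchanged crossings of the repaired segments.

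*Condition (R1).* For $k=0$, a composite trace has at most $M/2+O(S^9)$ edges in any petal.

Let $k\ge1$, and consider a cut of length $\ell$. If neither end is low, the composite gates are joined in the open cone by a path of length at most $1.02N$. By (W) the trace has at most one edge.

If one end $v$ is low, let $q$ be the composite gate beyond the other end. Then $t(q)-t(v)\ge0.97\ell$, and a path of length at most $1.01\ell$ in the cone joins $v$ to $q$. If this path meets the apex, then $t(q)\ge0.98N$. Otherwise its horizontal displacement is at most $3(t(q)-t(v))$. Either way $\Lambda(q)\supseteq\Lambda(v)$. So the composite trace is contained in a trace of the repaired segment adjoining the low end or ends. This proves (R1).

*Condition (R2).* By (5.1) and (d), there are no candidates of level above $k$.

In a candidate of level $k$, both cells must contain cuts. In the periodic case, tightness puts these cuts at most a period apart. If $c\equiv c'$, they belong to one unit. The two materials then total at most $N+O(S^9)<1.2N$, contrary to (d).

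Now take a candidate of level below $k$. By tightness, no composite crossing lies strictly between its two crossings. A composite crossing can take part only through its trace, with the low end of its cut facing the other crossing. By the inclusion of traces just proved, the candidate is a candidate of one repaired segment. So $c\not\equiv c'$.

This proves part 1. It also proves part 2 when there are cuts. Let $Q$ be the piece of a cut and put $x=\pi_Q(w^{-1}Q)$. Then $(w,x)$ is axial, and $(x,w^3x)$ is $0.94$-reduced.

**Step 4: the periodic case without cuts.** Now a whole period is one segment. If $k\ge1$, repair it and apply part 2 for $k-1$.

If $k=0$, the repair gives a pair $(x,wx)$ with $w=g$ in $G$ and $\mu_j\le N_j/S_0^2$ for all $j\ge0$.

The element $w$ stabilizes no piece. Otherwise it would move the foot of the projection of $x$ by at least $M$. Since the material is small, that projection and its image would lie high in one cone, which $w$ would then stabilize.

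Suppose some piece $Q$ has $d(\pi_Q(w^{-1}Q),\pi_Q(wQ))\ge\tau$. This gives an axial rail. By Lemma 3.1, each long crossing of its line agrees up to $O(1)$ with a crossing of some $(w^ix,w^{i+2}x)$. By (e) and (d), the rail is sound.

Suppose there is no such piece. Choose $P$ minimizing the distance from $P$ to $wP$ in $\mathcal T$, and redefine $x=\pi_P(wP)$. We claim that $(w,x)$ is flat. The first and last crossings of $(x,wx)$ have length at most $\tau+O(1)$.

If an intermediate piece $Q$ had a crossing longer than $4\tau$, one of its gates would be at distance at least $\tau$ from both $\pi_Q(w^{\pm1}Q)$. By Lemma 3.1, $Q$ would also be crossed by $(w^{-1}x,x)$ or by $(wx,w^2x)$. So $wQ$ or $w^{-1}Q$ would lie on $[P,wP]$, contradicting the choice of $P$. ∎

## 6. Choosing the machine

### 6.1 Certificates

A *derivation* of an equality in $G$ is an explicit product of conjugates of the defining relators. We define finite certificates for three kinds of claim, recursively.

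- **Red$(b)$**, the claim that $b$ is $0.94$-reduced. Check (R1) and list the finitely many candidates. For each candidate whose cells are in one $H$-orbit, write $c=hc_0$ and $c'=h'c_0$. Here $c_0$ is a petal at $o$ or the cone corresponding to $\langle g_j\rangle$ in the base piece. Supply a certificate for Ne$(h^{-1}h')$ or Out$_j(h^{-1}h')$, respectively.
- **Ne$(h)$**, the claim that $h\ne1$ in $G$. Supply a derivation of $h=v$, where $v\ne1$ in $H$, and a certificate for Red$(o,vo)$.
- **Out$_j(h)$**, the claim that $h\notin\langle w_j\rangle$ in $G$. Supply a derivation of $h=v$ and a certificate for Red$(x_j,vx_j)$. If the rail is flat, check that $v\notin\langle w_j\rangle$ in $H$. Otherwise supply certificates for Ne$(vw_j^{-m})$ for all $|m|\le2n$, where $n$ is the number of crossings of $(x_j,vx_j)$.

Given the rails they mention, certificates can be checked effectively, because $H$ is good.

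We say that Ne$(h)$ holds *up to area $A$* if $\operatorname{Area}(h)>A$. We say that Out$_j(h)$ does if $\operatorname{Area}(hw_j^{-m})>A$ for all $m$.

**Lemma 6.1.** *From a certificate $C$ one can compute an integer $|C|\geq 0$ such that, for every $A$, hypothesis (H$_{A+|C|}$) implies the claim up to area $A$.*

*Proof.* Induct on the certificate.

For Red, suppose $c'=kc$ with $\operatorname{Area}(k)\le A$. For petals this gives $\operatorname{Area}(h^{-1}h')\le A$. For cones it gives $\operatorname{Area}(h^{-1}h'w_j^{-m})\le A+\omega_j$ for some $m$.

Passing from $h$ to $v$ changes areas by at most the cost of the derivation. For Ne, apply Proposition 4.1(1) with the empty chain. For Out$_j$ with a flat rail, apply it with $b_1=(x_j,w_j^mx_j)$, which has weight $O(\tau)<M/K$. For an axial rail, Proposition 4.1(3) reduces the claim to the listed values of $m$. Here we need $b_1$ to be reduced up to the relevant area, which costs a further $B_j$.

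So we may take $|C|$ to be the sum, with multiplicity, of the costs of all derivations in $C$ and of $\omega_j+B_j$ for each use of Out$_j$. ∎

**Lemma 6.2.** *If (H$_A$) holds for all $A$, every $0.94$-reduced pair has a certificate.*

*Proof.* Induct on the highest level of a candidate. Take a candidate of level $j$, with $c=hc_0$ and $c'=h'c_0$.

The points $ho$ and $h'o$ are joined by a chain of reduced pairs of total weight $O(\delta N_j+S_j)$. It consists of two connectors, two edge paths of length at most $\delta N_j$, and the subpair $(q,p')$. If the two crossings coincide, use the trace between the connectors instead.

By Propositions 5.1 and 4.1(1), the pairs $(o,vo)$ and $(x_j,vx_j)$ needed for Ne or Out$_j$ can be chosen $0.96$-reduced and of weight less than $N_j/10$. This includes those needed for the claims Ne$(vw_j^{-m})$, since the light path of $g_j^{-m}$ adds only $O(\omega_j)$ to the chain.

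By (d), these pairs have candidates only at levels below $j$, so they have certificates. The remaining checks in $H$ succeed because $c\not\equiv c'$. ∎

### 6.2 The program

Consider the following procedure, which has an index $e$ as a parameter. It computes the presentations of $H$ and $G$ for this index, and treats all words $v$ in turn. For each word it searches simultaneously for:

- a derivation of $v=1$ in $G$;
- a rail $(w,x)$, a derivation showing that $w$ is conjugate to $v$ in $G$, and, unless the rail is flat, a certificate $C$ for Red$(x,w^3x)$ that mentions only levels already constructed.

In the first case it moves on to the next word. In the second case it first constructs the next level $j$, as follows.

Put $(w_j,x_j)=(w,x)$. Choose $B_j$ greater than $|C|$ and than all earlier $B_i$, taking $|C|=0$ for a flat rail. Choose a positive word $g$ with $\phi(g)=w$, and letters $s,\bar s$ with $\phi(\bar s)=\phi(s)^{-1}$. Take $n\ge2$ greater than the lengths of all earlier $g_i$, and set
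$$g_j=g\,(s^n\bar s^{\,n})^{100B_j}.$$
Compute $\omega_j$. Compute $N_{j-1}$ by running machine $e$ on the inputs below $j$. The output on input $j$ is $(g_j,S_j^{12})$.

By Kleene's recursion theorem, there is an index $e$ whose machine computes exactly the partial function defined by this procedure with parameter $e$. Fix such an index. The computations of $N_{j-1}$ halt, by induction on $j$. All computations in $H$, $Y$ and $\mathcal T$ halt for every index, since they only simulate the machine for bounded times.

**The standing assumptions hold.** We have $\phi(g_j)=w_j$, and (A1) holds by construction.

For (A2), let $\psi$ be the homogenized Brooks quasimorphism counting the word $s^n\bar s$ [Br]. It is conjugation invariant and has defect at most 12. It vanishes on letters and on $g_i$ for $i<j$, while $\psi(g_j)\ge100B_j$. So writing a nontrivial power of $g_j$ as a product of conjugates of letters, inverse letters and powers of earlier $g_i$ takes at least $3B_j$ factors. A single power of $g_i$ with $i\ge j$ already costs at least $3B_j$.

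**(H$_A$) holds for all $A$.** It is vacuous for $A=0$. Assume (H$_{A-1}$), and let $B_j\le A$. Since $A-B_j+|C|\le A-1$, Lemmas 6.1 and 3.2 show that the rail pairs of level $j$ are reduced up to area $A-B_j$.

Now apply Proposition 4.1(1) with the empty chain. As $H$ is torsion-free, it gives $\operatorname{Area}(w_j^m)>A-B_j$ for $m\ne0$. Likewise it gives $\operatorname{Area}(\phi(z))>A-1$ for every letter $z$. This proves (H$_A$). The argument applies whether or not every search halts.

**Every search halts.** Suppose the search for $v$ does not halt. Then $v\ne1$ in $G$, and the levels already constructed are all the levels that exist. By Proposition 5.1, $v$ is conjugate to the element of a sound rail. If this rail is not flat, Lemma 6.2 gives a certificate for it. So the search halts after all.

### 6.3 Proof of the Theorem

The group $G$ is finitely presented. For $1\ne v\in V_0$, the pair $(o,vo)$ has weight $O(1)$ and so is reduced. By Proposition 4.1(1), $v\ne1$ in $G$. Thus $V_0$ embeds in $G$. In particular $L$ embeds in $G$, and $a$ has infinite order in $G$.

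Since every search halts, every nontrivial element of $G$ is conjugate to some $w_j=\phi(g_j)$. In $G$ this equals $\iota(g_j)$, which is conjugate to $a$. Hence $G$ is infinite and torsion-free, and has exactly two conjugacy classes. ∎

## References

[BBF] M. Bestvina, K. Bromberg, K. Fujiwara, *Constructing group actions on quasi-trees and applications to mapping class groups*, Publ. Math. IHÉS 122 (2015).

[BORS] J.-C. Birget, A. Olshanskii, E. Rips, M. Sapir, *Isoperimetric functions of groups and computational complexity of the word problem*, Ann. of Math. 156 (2002).

[BH] M. Bridson, A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.

[Br] R. Brooks, *Some remarks on bounded cohomology*, Ann. of Math. Stud. 97 (1981).

[D] A. Darbinyan, *Groups with decidable word problem that do not embed in groups with decidable conjugacy problem*, Invent. Math. 224 (2021).

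[GS] V. Guba, M. Sapir, *On the conjugacy growth functions of groups*, arXiv:1003.1293.

[Ha] S. L. Hakimi, *On the degrees of the vertices of a directed graph*, J. Franklin Inst. 279 (1965).

[Hi] G. Higman, *Subgroups of finitely presented groups*, Proc. Roy. Soc. A 262 (1961).

[HNN] G. Higman, B. H. Neumann, H. Neumann, *Embedding theorems for groups*, J. London Math. Soc. 24 (1949).

[JL] D. Juan-Pineda, I. Leary, *On classifying spaces for the family of virtually cyclic subgroups*, Contemp. Math. 407 (2006).

[NP] B. Nucinkis, N. Petrosyan, *Hierarchically cocompact classifying spaces for mapping class groups of surfaces*, arXiv preprint, 2017.

[Ol] A. Olshanskii, *Geometry of Defining Relations in Groups*, Kluwer, 1991.

[Os] D. Osin, *Small cancellations over relatively hyperbolic groups and embedding theorems*, Ann. of Math. 172 (2010).

[PW] T. von Puttkamer, X. Wu, *Linear groups, conjugacy growth, and classifying spaces for families of subgroups*, arXiv:1704.05304.

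[R] E. Rips, *Subgroups of small cancellation groups*, Bull. London Math. Soc. 14 (1982).

[S] M. Sapir, *Aspherical groups and manifolds with extreme properties*, arXiv:1103.3873.
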